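# EDGE PERCOLATION ON A TRANSITIVE GRAPH OF SMALL DIAMETER

Claude

*Autonomous unpublished manuscript*

Let each edge of a connected vertex-transitive graph, with $n$ vertices and fixed degree $d$, be open with probability $p$. We show that there is an absolute constant $\alpha>0$ such that, if the diameter is at most $n^{\alpha}$, the phase transition has a window of width $n^{-1/3}$, as it does for the complete graph and for the random regular graph. At distance $\varepsilon$ below the window the largest component has order $\varepsilon^{-2}\log(\varepsilon^3n)$. Inside the window its order is $n^{2/3}$, and at distance $\varepsilon\le n^{-1/4}$ above the window its order is $\varepsilon n$. Nothing is assumed about girth or expansion, and the degree need not be large.

**1. Introduction and results.** Let $G$ be a connected $d$-regular graph with $n$ vertices and diameter $\Delta$. Open its edges independently with probability $p$. Write $\mathcal C(x)$ for the open component (cluster) of $x$, and $L_n$ for the size of the largest cluster. For transitive $G$ fix a vertex $o$, and put
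$$\tau(x,y)=P(x\leftrightarrow y),\qquad \chi=\chi(p)=\sum_x\tau(o,x).$$

It is easy to guess what should happen if $G$ has plenty of room. At distance $\varepsilon$ below the threshold a cluster should resemble a subcritical branching process, so that $\chi\approx\varepsilon^{-1}$ and the large clusters have about $\varepsilon^{-2}$ vertices. At distance $\varepsilon$ above the threshold a giant should hold about $\varepsilon n$ vertices. The two sizes meet at $\varepsilon=n^{-1/3}$, where $\chi\approx n^{1/3}$.

For the complete graph this picture is due to Bollobás [6] and Łuczak [17]. Answering a question of Benjamini, Pittel [22] confirmed it, up to logarithms, for the random $d$-regular graph, and Nachmias and Peres [20] obtained the sharp form. Those proofs reveal the graph together with the cluster, which cannot be done when $G$ is given in advance. Benjamini [3] expected critical clusters of size $O(n^{2/3})$ on expanders as well, and Alon, Benjamini and Stacey [2] located the threshold for expanders of large girth.

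The known results on the window for deterministic graphs use a small parameter. Borgs et al. [7] need the triangle diagram to be sufficiently small. Nachmias [19] treats transitive expanders whose girth is at least a specified multiple of $\log n$. The results for tori [13] rest on the lace expansion, which applies to spread-out models and to the nearest-neighbor model in dimension at least $11$ [11]. Recently a bound with no small parameter, implying the triangle condition, was obtained for *infinite nonamenable* transitive graphs [21].

We show that on a finite transitive graph a polynomial bound on the diameter suffices. Fix $d\ge3$, let $n\to\infty$, and assume that
$$G\ \text{is transitive and}\ \Delta\le n^{\alpha}.\tag{1.1}$$
Here $\alpha>0$ is an absolute constant, *independent of $d$*. Define $p^*$ by $\chi(p^*)=n^{1/3}$. Constants implied by $\lesssim$ and $\asymp$ depend only on $d$. "Whp" means with probability $1-o(1)$, and $X\asymp_P a$ means that $X/a$ and $a/X$ are bounded in probability.

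THEOREM 1 (Subcritical case). *Let $p=p^*-\varepsilon\ge p^*/2$, with $n^{1/3}\varepsilon\to\infty$. Then $\chi(p)\asymp\varepsilon^{-1}$, and whp*
$$L_n\asymp\varepsilon^{-2}\log(\varepsilon^3n).$$

THEOREM 2 (Nearcritical case). *If $n^{1/3}|p-p^*|$ is bounded, then $L_n\asymp_P n^{2/3}$.*

THEOREM 3 (Supercritical case). *Let $p=p^*+\varepsilon$, with $n^{1/3}\varepsilon\to\infty$. Then $L_n/(\varepsilon n)$ is bounded in probability. If also $\varepsilon\le n^{-1/4}$, then*
$$L_n\asymp_P\varepsilon n.$$

Condition (1.1) holds for all transitive expanders and all transitive graphs of diameter $n^{o(1)}$. It also holds for the tori $(\mathbb Z/L\mathbb Z)^k$ with any fixed generating set of $\mathbb Z^k$, once $k>1/\alpha$. Some power bound is needed, as the two-dimensional torus shows. Presumably every $\alpha<1/6$ will do; we do not compute ours. Unlike [22], we obtain orders of magnitude only, and we do not treat the second largest cluster.

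The proof shows that if $\tau$ decayed slowly, one of its level sets would be an approximate group, nearly invariant under bounded translations. By the theorem of Breuillard, Green and Tao [8], this forces a large diameter. (Their theory was used by Hutchcroft and Tointon [16] to bound the threshold away from $1$.) The approximate group comes from two inequalities whose proof builds on Gladkov's use of depth-first search [12].

*Conventions.* Throughout, $n$ is large and $p\ge1/(2d)$; note that $p^*>1/d$. Let $B(x,r)$ be the ball of radius $r$, and $B(r)=B(o,r)$. Let $T$ be the matrix $(\tau(x,y))$. For a matrix invariant under automorphisms, row sums equal column sums.

We use the Harris and BK inequalities freely. In particular $\tau(x,z)\ge\tau(x,y)\tau(y,z)$, so moving an endpoint a bounded distance changes $\tau$ by a bounded factor. Also, the probability that given vertices lie in distinct clusters, each with a given increasing property, is at most the product of the separate probabilities. We need the tree-graph bounds [1]:
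$$P(x\leftrightarrow y\leftrightarrow z)\le\sum_v\tau(x,v)\tau(y,v)\tau(z,v),\qquad E|\mathcal C(o)|^k\le(2k-3)!!\,\chi^{2k-1}.\tag{1.2}$$
Thus the size-biased cluster of $x$ contains $z$ with probability at most $T^2(x,z)$.

Section 2 proves the two inequalities, and Section 3 contains the group theory. In Section 4 we show that $\tau$ decays quickly, and in Section 5 that its tail is flat. Section 6 proves the theorems.

**2. Two inequalities for connection probabilities.**

LEMMA 1. (i) *On any finite graph, with arbitrary edge probabilities,*
$$P(a\leftrightarrow w,\ v\leftrightarrow b,\ a\not\leftrightarrow b)\ge\tau(a,w)\tau(v,b)-12\sqrt{\tau(a,w)\tau(w,b)\tau(a,v)\tau(v,b)}.$$
(ii) *On a finite transitive graph, if $\tau(a,w)\ge t$ for all $w\in A$, then*
$$\sum_{w,w'\in A}\tau(w,w')\ge10^{-6}\,t|A|^2.$$

NOTE. For $v=b$, part (i) is Gladkov's three-point inequality [12], with a worse constant.

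PROOF. Replace vertices by trees of surely open edges, so that degrees are at most $3$ and $a$ is a leaf different from $b$. Run a depth-first search from $a$. At each newly reached vertex a fair coin orders the onward edges, and an edge is examined only if it leads to an unreached vertex. Stop when $b$ is reached or $\mathcal C(a)$ is exhausted.

Let $\mathcal F_t$ be the history just before the $t$th examined edge $e_t$ is revealed, and $\mathcal F$ the whole history. On $\{a\leftrightarrow b\}$ the final stack is an open path $\gamma$ from $a$ to $b$. Call $w$ *live* if it is joined to $\gamma$ by a possibly empty path of unexamined open edges. Put $Z_w=P(w\text{ is live}\mid\mathcal F)$, with $Z_w=0$ if $a\not\leftrightarrow b$.

*Upper bounds.* Cut $\gamma$, in an $\mathcal F$-measurable way, into consecutive segments $\gamma_1,\dots,\gamma_k$. Given increasing events $\mathcal A_i$, let $Y_i$ be the conditional probability that $\gamma_i$ and the unexamined open edges together witness $\mathcal A_i$. Then
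$$E\Big[\prod_iY_i;\ a\leftrightarrow b\Big]\le\prod_iP(\mathcal A_i).\tag{2.1}$$
This is a decision-tree BK inequality, as in [12]. To prove it, take $k$ configurations that agree on the first $t$ examined edges and are independent elsewhere. Let $q_t$ be the probability that each $\mathcal A_i$ has a witness in the $i$th configuration, no two witnesses using the same one of these $t$ edges.

Condition on everything except the copies of the next edge. If the event needs that edge when its copies are tied, then just one witness uses it. With the copies untied, the event still occurs whenever the copy belonging to that witness is open. Hence $q_{t+1}\le q_t$, and (2.1) follows.

Let the *position* of a live $w$ be the first vertex of $\gamma$ to which it is so joined. Cutting $\gamma$ at a conditional median of this position gives
$$EZ_w^2\le4\tau(a,w)\tau(w,b).\tag{2.2}$$
If the median for $w$ is not later than that for $w'$, cut at the lower quartile for $w$ and the upper quartile for $w'$. Using Harris' inequality on the middle segment, we get
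$$EZ_w^2Z_{w'}^2\le256\,\tau(w,w')\big[\tau(a,w)\tau(w',b)+\tau(a,w')\tau(w,b)\big].\tag{2.3}$$

*An identity.* Let $p_t$ be the probability of $e_t$, and let $\pi_t=P(e_t\text{ is pivotal for }a\leftrightarrow w\mid\mathcal F_t)$. Let $I_t$ indicate that $e_t$ is open and pivotal for $a\leftrightarrow b$. Let $B_t$ be the cluster of $b$ with $e_t$ closed, and put $x_t=(1-p_t)\pi_tI_t$.

Consider the martingales $P(a\leftrightarrow w\mid\mathcal F_t)$ and $P(v\leftrightarrow b,\,a\not\leftrightarrow b\mid\mathcal F_t)$. Their increments at step $t$ have covariance $-E[x_t;\,v\in B_t\mid\mathcal F_t]$. So, with $P_2$ denoting the left side of (i),
$$\tau(a,w)\tau(v,b)-P_2=\tau(a,w)P(a\leftrightarrow v\leftrightarrow b)+E\sum_tx_t\mathbf 1(v\in B_t).\tag{2.4}$$
For $v=w$ we have $P_2=0$.

*A second moment.* We claim that
$$E[x_s\mid\mathcal F_s]\quad\text{and}\quad E\Big[I_s\sum_{t>s}x_t\Bigm|\mathcal F_s\Big]\quad\text{are at most}\quad P(I_s=1,\ w\in B_s\mid\mathcal F_s).\tag{2.5}$$
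Fix $\mathcal F_s$. Let $O$ be the reached set and $z$ the unreached end of $e_s$. Let $\nu$ be percolation on the other unexamined edges, conditioned on $z\not\leftrightarrow O$. The event $I_s=1$ says that $e_s$ is open, $z\not\leftrightarrow O$ and $z\leftrightarrow b$.

We use the theorem of van den Berg, Häggström and Kahn [4, Theorem 1.5]: given $R\not\leftrightarrow O$, functions increasing in the cluster of $R$ and decreasing in the cluster of $O$ are positively correlated. As $\pi_s\le\nu(z\leftrightarrow w)$, this gives the first bound.

For the second, continue the search inside the cluster of $z$ under $\nu$. At time $t$ let $R$ be the part of that cluster already reached, and $u$ the unreached end of $e_t$. Given that $e_t$ is closed, the remaining edges have law $\nu_0=P(\cdot\mid R\not\leftrightarrow O)$. Given that it is open, they have law $\nu_1=\nu_0(\cdot\mid u\not\leftrightarrow O)$. The quoted theorem gives $\nu_1(w\leftrightarrow R)\ge\nu_0(w\leftrightarrow R)$. So opening $e_t$ raises the conditional probability of $z\leftrightarrow w$ by at least
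$$\nu_1(w\leftrightarrow u,\ w\not\leftrightarrow R)\ge\frac{\pi_t\,P(R\not\leftrightarrow O)}{P(R\cup\{u\}\not\leftrightarrow O)}\ge\pi_t .$$
The first inequality here follows by conditioning on the cluster of $u$.

Likewise opening $e_t$ raises the conditional probability of $z\leftrightarrow b$ by at least $\nu_1(b\leftrightarrow u,\ b\not\leftrightarrow R)$. By Harris, $e_t$ is closed with conditional probability at least $1-p_t$. Summing the covariances of these two $\nu$-martingales gives $E_\nu\sum_{t>s}x_t\le\nu(z\leftrightarrow w,\ z\leftrightarrow b)$, the sum being over this part of the search. This proves (2.5).

By (2.5), and (2.4) with $v=w$, we have $E(\sum x_t)^2\le3\tau(a,w)\tau(w,b)$. Hence $U=\tau(a,w)\mathbf 1(a\leftrightarrow b)+\sum x_t$ satisfies
$$EU^2\le9\tau(a,w)\tau(w,b).\tag{2.6}$$

*Turning one coin.* Suppose that $a\leftrightarrow v\leftrightarrow b$ and $v$ is not live. Consider the open component of $v$ after the vertices of $\gamma$ are removed. It was entered from some $z\in\gamma$ and searched completely, and it has no open edge to a later vertex of $\gamma$. Turn over the coin at $z$. The search finds the same $\gamma$, and now $v$ is live.

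This map is injective, since $z$ is the last vertex of $\gamma$ with an open edge to that component. If $I_t=1$ and $v\in B_t$, then $z\in B_t$, so the map preserves $x_t$. Thus the right side of (2.4) is at most $2E[U;\,v\text{ is live}]$. Given $\mathcal F$, the variable $U$ is decreasing and being live is increasing. Therefore
$$\tau(a,w)\tau(v,b)-P_2\le2E[UZ_v]\le6\sqrt{\tau(a,w)\tau(w,b)\,EZ_v^2}.$$
With (2.2) this is (i). For $v=w$ it gives $EZ_w^2\ge\tau(a,w)\tau(w,b)/36$.

Finally let $Q_b=\sum_{w\in A}Z_w^2/\tau(a,w)$, which vanishes unless $a\leftrightarrow b$. We have $\sum_bEQ_b\ge|A|\chi/36$, while (2.3) gives $\sum_bEQ_b^2\le512\chi t^{-1}\sum_{w,w'\in A}\tau(w,w')$. Since $(\sum_bEQ_b)^2\le\chi\sum_bEQ_b^2$, part (ii) follows. □

**3. Level sets and approximate groups.** Let $\Gamma=\mathrm{Aut}(G)$. Normalize the size $|\cdot|$ of its subsets so that the stabilizer of $o$ has size $1$. Put $\Sigma=\{g:go\in B(1)\}$. Then $|\Sigma^k|=|B(k)|$ and $\Sigma^\Delta=\Gamma$.

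A *$K$-approximate group* is a symmetric set $H\ni1$ such that $H^2$ is covered by $K$ left translates of $H$. We use two theorems, in which $C$ depends only on $K$.

(A) (Tao [23, Section 5].) If $xy=x'y'$ for at least $|A|^3/K$ quadruples from $A$, then there is a $C$-approximate group $H$, with $|H|\le C|A|$, a left translate of which contains at least a fraction $1/C$ of $A$. (Here sizes are cardinalities.)

(B) (Breuillard, Green and Tao [8, Section 1].) If $H$ is a $K$-approximate group, then $H^4$ contains a symmetric set $D\ni1$ with $|D|\ge|H|/C$ and $|D^m|\le Cm^C|D|$ for all $m\ge1$.

LEMMA 2. *Let $X\ne\emptyset$ lie in a left translate of a $K_0$-approximate group $H$, and let $|Y|\le K|X|$. Let $\sigma$ be a product of $r$ independent uniform elements of $\Sigma$, where $r$ is large in terms of $K_0,K,d$. If $E|\sigma X\cap Y|\ge|X|/K$, then*
$$n\le C(K_0,K)\,\Delta^{C(K_0)}|H|.$$

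NOTE. The exponent does not depend on $K$. This is why $\alpha$ will not depend on $d$.

PROOF. Conjugating $H$ and translating $X,Y$ on the right, assume $X\subseteq H$. Let $M$ be the average of the left translations by $\Sigma$, and $\psi=M^r\mathbf 1_Y$. By the spectral theorem, $\|\psi\|^2-\|M\psi\|^2\le|Y|/r$. As $s\psi$ depends only on $so$, it follows that $\|s\psi-\psi\|\le(d+1)\sqrt{|Y|/r}$ for $s\in\Sigma$.

Hence, for a given $m$ and large $r$, we have $\langle\mathbf 1_{gX},\psi\rangle\ge|X|/(2K)$ for all $g\in\Sigma^m$. Since $\psi$ has mass $|Y|$, at most $2K^2$ of these sets $gX$ are pairwise disjoint. So $\Sigma^m$ is covered by $2K^2$ translates of $H^2$.

Take $D$ from (B). Then $|\Sigma^mD|\le N|D|$, with $N=N(K_0,K)$. Take $m>N$, and choose nested maximal sets $E_j\subseteq\Sigma^j$, containing $1$, whose translates of $D$ are disjoint. Some $j<m$ has $E_{j+1}=E_j$, so $\Sigma E_j\subseteq E_jD^2$. By induction $\Gamma\subseteq E_jD^{2\Delta}$, and (B) finishes the proof. □

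A first consequence, for $\alpha$ small, is that
$$|B(i)|\gtrsim i^{10},\qquad i\le\Delta.\tag{3.1}$$
Indeed, if $|B(i)|<i^{10}$ and $i$ is large, then $|B(5j)|\le5^{21}|B(j)|$ for some $j\in[\sqrt i,i/5]$. By Ruzsa's covering lemma $\Sigma^{2j}$ is a $5^{21}$-approximate group. Lemma 2, with $X=\Sigma^j$ and $Y=H=\Sigma^{2j}$, contradicts (1.1).

Let $\chi[m]$ be the sum of the $m$ largest values of $\tau(o,\cdot)$, extended linearly to real $m\ge0$. If a random vertex $z$ has atoms at most $1/m$, then $E\tau(x,z)\le\chi[m]/m$ for every $x$.

LEMMA 3. *Let $\beta\in(0,1)$ and $F=\max_{m\in\mathbb N}\chi[m]/m^\beta$. There is $t>0$ such that $A=\{x:\tau(o,x)\ge t\}$ and $V=|A|$ satisfy*
$$FV^\beta\asymp tV\asymp\chi[V],\qquad \#\{x:\tau(o,x)\ge ut\}\lesssim Vu^{-1/(1-\beta)}\quad(u>0).\tag{3.2}$$
*There is also $X\subseteq\{g:go\in A\}$, with $|X|\gtrsim V$, lying in a left translate of a $K_0$-approximate group $H$ with $|H|\lesssim V$. All constants, including $K_0$, depend only on $\beta$.*

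PROOF. Let $m$ attain the maximum, and let $t$ be the $m$th largest value. Comparing $m$ with $m-1$ gives $t\ge\beta\chi[m]/m$. If $l$ values are at least $ut$, then $lut\le\chi[m](l/m)^\beta$. This yields $V\asymp m$ and (3.2).

By Lemma 1(ii), $\sum_{w,w'\in A}\tau(w,w')\ge10^{-6}tV^2$. Terms below $10^{-7}t$ contribute at most a tenth of this bound. By (3.2), so do terms above $Ct$, for a suitable $C$. Thus a fixed fraction of the pairs in $A^2$ have $\tau(w,w')\ge10^{-7}t$.

Consequently a fixed fraction of the quotients $g^{-1}g'$, for $g,g'$ in the symmetric set $\{g:go\in A\}$, fall in a set of size $O(V)$. By the Cauchy–Schwarz inequality, (A) applies. □

**4. Decay of the connection probabilities.** Let $f\ge0$ be symmetric and increasing, and $y\in B(r)$. Open the edges of a geodesic from $o$ to $y$ one at a time, stopping just before the two become connected. This shows that
$$E[f(|\mathcal C(o)|,|\mathcal C(y)|);\,o\not\leftrightarrow y]\le C_r\max_{v\sim o}E[f(|\mathcal C(o)|,|\mathcal C(v)|);\,o\not\leftrightarrow v].\tag{4.1}$$

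4.1. *A rough bound.*

LEMMA 4. *If $\chi\le n^{1/2}$, then $\chi[m]\lesssim m^{3/4}$ for all $m$.*

PROOF. Apply Lemma 3 with $\beta=3/4$; then $V\lesssim n^{2/3}$. Hutchcroft's two-ghost inequality [14] says that the ends of an edge lie in distinct clusters, each touching at least $s$ edges, with probability at most $66d[(1-p)/(ps)]^{1/2}$.

Let $y\in B(r)$ and $A_y=\{b:\tau(y,b)\ge t\}$. By (4.1),
$$\sum_{a\in A,\,b\in A_y}P(a\leftrightarrow o,\ y\leftrightarrow b,\ o\not\leftrightarrow y)\le V\sum_{s\le V}C_rs^{-1/2}\le C_r'F^{-2}t^2V^2.$$
So all but a fraction $2C_r'F^{-2}$ of the terms are below $t^2/2$. For these pairs Lemma 1(i) gives $\tau(a,y)\tau(o,b)\ge t^2/576$. At least half of the $a\in A$ have $\tau(a,y)\le2\chi[V]/V\lesssim t$. Hence $\tau(o,b)\ge ct$ for all but a fraction $4C_r'F^{-2}$ of the $b\in A_y$, with $c$ absolute.

If $F$ is large in terms of $r$, then $Y=\{g:\tau(o,go)\ge ct\}$ contains half of $\sigma X$ for every $\sigma\in\Sigma^r$. Lemma 2 gives $n\lesssim\Delta^Cn^{2/3}$, contrary to (1.1). So $F$ is bounded. □

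Since $\chi[m]\ge mp^m$, Lemma 4 also shows that $p$ is bounded away from $1$ when $\chi\le n^{1/2}$.

4.2. *A sharper bound.*

LEMMA 5. *If $\chi\le n^{1/20}$, then $\chi[m]\lesssim m^{1/10}$ for all $m$.*

PROOF. Take $t,V,X,H$ from Lemma 3 with the *smaller* exponent $1/15$; then $V\lesssim n^{3/4}$. We choose constants $r_0,\kappa,\lambda,k,F_1$, in this order. Implied constants do not depend on $k$ or $F_1$.

Suppose that $\chi[W]\ge F_1W^{1/10}$ for some integer $W$, and take the least one. Fix a vertex $a$. Let $\mathcal W$ consist of $W$ vertices with the largest values of $\tau(a,\cdot)$, and let $s$ be the least of these values. Minimality gives
$$s\ge\tfrac1{10}F_1W^{-9/10},\qquad\chi[m]\le2F_1m^{1/10}\quad(0\le m\le W).\tag{4.2}$$
In particular $\chi[W]\le20sW$.

*A random route.* Let
$$g=u_1\cdots u_k\,\sigma\,u_k'\cdots u_1',$$
where $u_i,u_i'$ are uniform in $\Sigma^{2^i}$, $\sigma$ is a product of $2^k$ uniform elements of $\Sigma$, and all factors are independent. Join the images of $o$ under successive partial products by translates of fixed geodesics. This gives a route from $o$ to $go$.

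A given vertex of the $i$th geodesic, $2\le i\le k$, has atoms at most $1/|B(2^{i-1})|$. Each later vertex has atoms at most $1/|B(2^k)|$. By (3.1) and Lemma 4, the sum of $\tau(o,z)$ over the route outside $B(r_0)$ has mean $O(1/r_0)$. The same holds from the other end.

If $o$ and $go$ are more than $2r_0+1$ apart, choose within the route a self-avoiding *wire* from $B(o,r_0)$ to $B(go,r_0)$, whose interior $I$ avoids both balls. Otherwise put $I=\emptyset$.

Independently choose $\varphi\in\Gamma$ uniformly subject to $\varphi o\in\mathcal W$, and $u$ uniformly in $X$. Put $x=\varphi o$, $y=\varphi go$ and $b=\varphi guo$. Then $\tau(y,b)\ge t$. Given the route, each $\varphi z$ has atoms at most $1/W$; given also $\varphi$, the vertex $b$ has atoms $O(1/V)$. So, for large $r_0$, with probability at least $1/2$,
$$\sum_{z\in\varphi I}\tau(a,z)\tau(z,x)\le\frac s2,\qquad\sum_{z\in\varphi I}\tau(y,z)\tau(z,b)\le\frac t2,\qquad\tau(a,y)\le100s.\tag{4.3}$$

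*Using the wires.* Fix the route and a vertex $b$. Let $\Phi=\Phi(b)$ be the set of $\varphi$ such that $x\in\mathcal W$, $\tau(y,b)\ge t$, (4.3) holds, and
$$\tau(x,b)\le\kappa t.\tag{4.4}$$
We claim that
$$\tau(a,b)\gtrsim t\,(|\Phi|/W)^{9/10}.\tag{4.5}$$

Let $\varphi\in\Phi$. Then $\tau(x,y)\le\kappa$, so the wire exists if $\kappa$ is small. Prescribe that the edges of the wire and of the balls $B(x,r_0)$, $B(y,r_0)$ be open, and that all other edges touching $\varphi I$ be closed. The probability $q$ of this does not depend on $\varphi$.

Let $\tau'$ refer to $G\setminus\varphi I$ with both balls open. By BK and (4.3), $\tau'(a,x)\ge\tau(a,x)/2$ and $\tau'(y,b)\ge\tau(y,b)/2$. Moreover, with constants independent of $\kappa$,
$$\tau'(a,y)\lesssim\tau(a,x),\qquad\tau'(x,b)\lesssim\tau(x,b)+\tau(x,y)\tau(y,b)\lesssim\kappa\,\tau(y,b).$$
Let $\mathcal E_\varphi$ be the event that the prescription holds and that, off $\varphi I$, we have $a\leftrightarrow x$, $y\leftrightarrow b$ and $x\not\leftrightarrow y$. For small $\kappa$, Lemma 1(i) and BK give
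$$P(\mathcal E_\varphi)\asymp w_\varphi:=q\,\tau(a,x)\tau(y,b).$$

Put $N=\int_\Phi\mathbf 1(\mathcal E_\varphi)w_\varphi^{-1}\,d\varphi$. Then $EN\asymp|\Phi|$, and $N>0$ implies $a\leftrightarrow b$. Pairs $\varphi,\varphi'$ whose wires and balls touch contribute at most $C_k|\Phi|/(st)$ to $EN^2$.

For any other pair, on $\mathcal E_\varphi\cap\mathcal E_{\varphi'}$ a self-avoiding open path from $a$ to $b$ crosses both wires, say that of $\varphi$ first. It contains three disjoint subpaths that use no prescribed edge: from $a$ to $B(x,r_0)$, from $B(y,r_0)$ to $B(x',r_0)$, and from $B(y',r_0)$ to $b$. So this order has probability $\lesssim q^2\tau(a,x)\tau(y,x')\tau(y',b)$. The factor $q^2$ cancels, and
$$EN^2\lesssim\frac{|\Phi|\,(\chi[|\Phi|]+C_k)}{st}.$$
A nonempty $\Phi$ is a union of cosets of the pointwise stabilizer of the route. Enlarging $C_k$, we therefore have $|\Phi|\ge1/C_k$. Take $F_1\ge C_k^2$. Then (4.5) follows from (4.2) and the second moment inequality.

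*Conclusion.* Return to the random choice of $\varphi$ and $u$. By (4.5) and (3.2), the probability that (4.3) and (4.4) hold while $\tau(a,b)<\lambda t$ is
$$\lesssim\frac1V\sum_{b:\,\tau(a,b)<\lambda t}\Big(\frac{\tau(a,b)}t\Big)^{10/9}\lesssim\lambda^{10/9-15/14}.$$
Fix $\lambda\le\kappa$ making this at most $1/4$. With probability at least $1/4$, either $\tau(a,b)\ge\lambda t$ or $\tau(x,b)\ge\lambda t$.

Fix $\varphi$ and all $u_i,u_i'$ so that this remains true for random $\sigma$ and $u$. There are then only $O(V)$ such vertices $b$. So Lemma 2 applies to the set $u_k'\cdots u_1'X$, with $K$ independent of $k$ and $K_0$ absolute. For large $k$ it gives $n\lesssim\Delta^Cn^{3/4}$, contrary to (1.1). □

4.3. *Consequences.* Let $\chi\le n^{1/20}$. By Lemma 5, $\tau(o,\cdot)$ is bounded in $\ell^{9/8}$. By Young's inequality on $\Gamma$, $T^m(o,\cdot)$ is bounded in $\ell^9$ for $m\le8$. Hence
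$$ET^m(o,z)\lesssim\eta^{1/9}\quad\text{if $z$ has atoms at most }\eta,\qquad m\le8.\tag{4.6}$$

We recall the argument of Aizenman and Newman [1]. Russo's formula gives
$$(1-p)\chi'=\sum_{v\sim o}E[|\mathcal C(o)||\mathcal C(v)|;\,o\not\leftrightarrow v]\le d\chi^2.$$
Conditioning on $\mathcal C(o)$ and using (1.2), we have
$$E[|\mathcal C(o)||\mathcal C(y)|;\,o\not\leftrightarrow y]\ge\chi^2(1-T^3(o,y)).$$
By (4.1), therefore,
$$\chi'\asymp\chi^2\quad\text{whenever $T^3(o,y)\le1/2$ for some $y$ at bounded distance from $o$.}\tag{4.7}$$
By (4.6) this is the case for $\chi\le n^{1/20}$.

**5. Spreading over the graph.** Define $p_0<p_1$ by $\chi_0:=\chi(p_0)=n^{1/40}$ and $\chi_1:=\chi(p_1)=n^{1/20}$. By (4.7), $\delta:=p_1-p_0\asymp1/\chi_0$. For a connected subgraph $\mathcal K$, let $\mathrm{wt}(\mathcal K)$ be the probability that it is a cluster.

5.1. *A fixed fraction is flat.* We rearrange a cluster at many pivotal places, somewhat as in the pivot algorithm for self-avoiding walks [18].

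LEMMA 6. *At $p=p_0$ we have $\sum_w\min\{\tau(o,w),\chi/n\}\gtrsim\chi$.*

PROOF. Let $(\mathcal A,x)$ and $(\mathcal B,y)$ be rooted connected subgraphs. A *move* consists of $h\in\Gamma$ and a path of at most $r$ edges from $x$ to $hy$, such that $\mathcal A$, $h\mathcal B$ and the interior of the path are pairwise disjoint. The total measure of the moves is bounded in terms of $r$. Call the pair *loose* if, for some $g,g'$, the element $gsg'$ occurs in a move for all $s\in\Sigma$ outside a set of size $1/4$.

*Loose pairs are common.* Take $x_0,y_0$ independent and uniform in $B(r_1)$. Let $\mathcal A,\mathcal B$ be independent size-biased clusters of these points, and $\xi,\xi'$ geodesics from $o$ to them. For $s\in\Sigma$, the probability that $\mathcal A$ meets $s(\mathcal B\cup\xi')$, or that $s\mathcal B$ meets $\xi$, is $\lesssim r_1|B(r_1)|^{-1/9}$ by (4.6). By (3.1) this is as small as we wish for a large constant $r_1$.

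Put $r=2r_1+1$, and root $\mathcal A,\mathcal B$ at their first vertices on $\xi,\xi'$. They are then loose with probability at least $1/2$. The roots have moved a bounded distance. So two independent size-biased clusters with their own roots are loose with probability $\gtrsim1$.

Now choose $(\mathcal K,w)$, with $o,w\in\mathcal K$, with probability $\mathrm{wt}(\mathcal K)/\chi$. A *corridor* is a path of at most $r$ edges, all pivotal for $o\leftrightarrow w$, whose interior vertices have degree $2$ in $\mathcal K$. Removing it leaves two parts $\mathcal A\ni o$ and $\mathcal B\ni w$, rooted at its ends. Put
$$\rho=\frac{\mathrm{wt}(\mathcal K)}{\mathrm{wt}(\mathcal A)\,\mathrm{wt}(\mathcal B)}\gtrsim1.$$
Let $Y$ be the sum of $1/\rho$ over the corridors with loose parts. By the preceding paragraph and transitivity, $EY\gtrsim\chi$. By BK, the number of corridors has second moment $O(\chi^2)$. Hence $Y\gtrsim\chi$ with probability $\gtrsim1$.

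*Marks.* Mark the corridors independently with probability $u=\chi^{-2/3}$. Call the outcome *separated* if the marked corridors are disjoint and cut $\mathcal K$ into pieces $\mathcal K_0,\dots,\mathcal K_N$, with nonconsecutive pieces more than $2r+1$ apart.

If this fails, then either two marks overlap, or the part before one mark comes within distance $2r+1$ of the part beyond a later one. By (1.2) the probability is
$$\lesssim u^2\chi\max_zT^5(o,z)\lesssim u^2\chi=o(1).$$
Also $N\le\chi^{1/2}$ whp. Let $\mu$ be the law of the marked configuration, restricted to separated outcomes with $N\le\chi^{1/2}$. For these outcomes the ratio $\rho_i$ of the $i$th mark is determined by that corridor and $\mathcal K_{i-1},\mathcal K_i$.

*Rearrangement.* For $i=1,\dots,N$ in turn, choose a move for $(\mathcal K_{i-1},\mathcal K_i)$ with density $c/\rho_i$; with the remaining probability do nothing. Here $c$ is a small constant. Replace the corridor by the new path, and apply $h$ to everything beyond it, including $w$. Declare failure if the result is not separated.

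The flow between two separated configurations is proportional to $\mathrm{wt}(\mathcal A)\mathrm{wt}(\mathcal B)$ times the probability of the marks. A move changes the number of corridors by $O(1)$, so the flow is symmetric up to a factor $1+O(u)$. Thus each step takes $\mu$ to a measure at most $(1+O(u))\mu$. Since $uN\to0$, the law of the surviving configuration is at most $2\mu$ at every stage.

The total flow into failure is $O(u\chi)$ times the probability of the following event, for two independent size-biased marked clusters with nearby roots: the part of one that lies beyond a mark, seen from its root, comes within distance $2r+1$ of the other. That part contains $z$ with probability $\lesssim uT^3(x,z)$. So failure has probability $\lesssim u^2\chi\max_zT^5(o,z)=o(1)$.

*The endpoint.* Unless there is a failure, the final endpoint is $h_1h_2\cdots h_Nw$. Here, given the initial configuration, the $h_i$ are independent, and $h_i$ has the law of the $i$th step performed on that configuration.

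Suppose that the $i$th mark has loose parts. Then the law of $h_i$ contains, with weight $\gtrsim1/\rho_i$, the uniform law on some $gSg'$, where $S\subseteq\Sigma$ and $|\Sigma\setminus S|\le1/4$. Let $f$ be a function on the vertices with mean zero and norm one. Let $\bar f$ be the average of $sf$ over $S$, and $\zeta^2=1-\|\bar f\|^2$, which is the average of $\|sf-\bar f\|^2$.

For each $s\in\Sigma$, at least half of the elements $k$ of the stabilizer have $k,sk\in S$. Hence $\|s\bar f-\bar f\|\lesssim\zeta$. As $\Gamma=\Sigma^\Delta$ and $\bar f$ has mean zero, $\|\bar f\|\lesssim\Delta\zeta$, so $\zeta\gtrsim1/\Delta$. Averaging over $h_i$ therefore contracts mean-zero functions by a factor $1-c'/(\rho_i\Delta^2)$.

With probability $\gtrsim1$, the sum of $1/\rho_i$ over these marks is $\gtrsim u\chi=n^{1/120}$. If $\alpha\le1/300$, the conditional law of $h_1\cdots h_Nw$ is then at most $2/n$ everywhere. Discarding failures, we have a measure of mass $\gtrsim1$ that is bounded both by $2/n$ and by $2\tau(o,\cdot)/\chi$. □

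5.2. *Nearly all is flat.* We now use the flat part at $p_0$ as a supply of long links at $p_1$. In this subsection $\tau$, $T$ and $\chi[\cdot]$ refer to $p_1$.

LEMMA 7. *For all $m$, $\ \chi[m]\lesssim\sqrt{\chi_0\chi_1}+\chi_1m/n$.*

PROOF. Couple the two percolations, and call an edge *new* if it is open at $p_1$ only. Call a path $\gamma$ from $w$ to $w'$ *good* if $T^4(w,w')\le1/\log n$ and there are $x\in B(w,r_2)$ and $x'\in B(w',r_2)$ at which $T^3\mathbf 1_\gamma\le1/10$.

For the size-biased $p_0$-cluster $\mathcal K$ of $w$, and $x$ uniform in $B(w,r_2)$, (4.6) gives
$$E\,T^3\mathbf 1_{\mathcal K}(x)\le ET^5(w,x)\lesssim|B(r_2)|^{-1/9}.$$
The same holds at a uniform vertex $w'$ of $\mathcal K$, and $ET^4(w,w')\lesssim\chi_0^{-1/9}$. So, for a large constant $r_2$, the $p_0$-connections with no good open path make up an arbitrarily small fraction of $\chi_0$.

Let $E(w,w')$ be the event that there is a good $p_0$-open path from $w$ to $w'$, thinned by an independent coin if its probability exceeds $\chi_0/n$. By Lemma 6, $J(w,w')=P(E(w,w'))$ satisfies
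$$J\le\chi_0/n,\qquad\sum_{w'}J(w,w')\asymp\chi_0.$$

Let $h(a,x)\in[0,1]$ be a function of $\tau(a,x)$ with $\sum_xh(a,x)=m$ and $\sum_xh(a,x)\tau(a,x)=\chi[m]$. Put $\bar h(a,w)=\sum_{x\in B(w,r_2)}h(a,x)$. Let $N_{ab}$ count, with weight $\bar h(a,w)\bar h(b,w')$, the quadruples $(w,w',e,e')$ such that:

(a) $e$ and $e'$ are new edges in $B(w,r_2)$ and $B(w',r_2)$, pivotal for $a\leftrightarrow b$ in this order;

(b) their inner ends lie in the $p_0$-cluster of $w$, and $E(w,w')$ occurs.

*First moment.* Condition on $E(w,w')$, and let $\gamma$ be the first good open path in a fixed order. It determines $x$ and $x'$. By Harris, given $\gamma$, the $p_1$-cluster $\mathcal K$ of $w$ contains $z$ with probability at most $T\mathbf 1_\gamma(z)$.

Take independent clusters $\mathcal A$ of $x$ and $\mathcal B$ of $x'$, biased by $\sum_{a\in\mathcal A}h(a,x)$ and $\sum_{b\in\mathcal B}h(b,x')$. By (1.2), $P(z\in\mathcal A)\le T^2(x,z)$, and similarly for $\mathcal B$. So each of them meets $\mathcal K$ with probability at most $1/10$. They meet each other, or the ball at the opposite end, with probability $O(T^4(w,w'))=o(1)$.

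A given vertex $z$ of the two balls lies in $\mathcal K$ but not in the $p_0$-cluster of $w$ with probability $\lesssim\delta\,T^2\mathbf 1_\gamma(z)=o(1)$. Thus with probability at least $1/2$ none of these events occurs.

In that case join $\mathcal A$ to $\mathcal K$ by a part of a geodesic from $x$ to $w$ whose interior avoids both. Make its last edge new and its other edges $p_0$-open. Join $\mathcal B$ likewise. The weight of the resulting two-level cluster is $\gtrsim\delta^2$ times the product of the three weights. Given $w,w'$, it arises in boundedly many ways. Hence
$$M_1:=\sum_bEN_{ab}\gtrsim\delta^2\chi_0\,\chi[m]^2\asymp\chi[m]^2/\chi_0.$$

*Second moment.* No new pivotal edge lies strictly between $e$ and $e'$. So two quadruples either have the same two edges, or occur one after the other, possibly sharing an edge. The first case contributes $O(M_1)$. In the second, closing the pivotal edges leaves distinct clusters, and the contribution is at most a constant times
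$$\sum_{b,w,w',v,v'}\bar h(a,w)\bar h(b,w')\bar h(a,v)\bar h(b,v')\,\tau(a,w)J(w,w')\big[\delta^4\tau(w',v)+\delta^3\mathbf 1_{v\in B(w',2r_2)}\big]J(v,v')\tau(v',b).$$
Bound $J(v,v')$ by $\chi_0/n$, and sum over $v',v,b,w',w$ in this order. We obtain
$$\sum_bEN_{ab}^2\lesssim M_1+\frac{\chi[m]^2(\chi[m]+\chi_0)}{\chi_0^2}\cdot\frac mn.$$
Since $M_1^2\le\chi_1\sum_bEN_{ab}^2$, either $\chi[m]^2\lesssim\chi_0\chi_1$ or $\chi[m]^2\lesssim(\chi[m]+\chi_0)\chi_1m/n$. The lemma follows. □

COROLLARY 1. *There is a constant $\theta\in(0,1]$ such that, with $\chi(\bar p)=\theta n^{1/3}$,*
$$\chi'\asymp\chi^2,\qquad T^4(o,o)\lesssim1+\chi^4/n,\qquad 1/(2d)\le p\le\bar p.$$

PROOF. For $p\le p_1$ this is in Section 4.3. By Lemma 7, $T_{p_1}$ is at most $C\chi_1/n$ plus a nonnegative invariant matrix with row sums $O(\chi_1n^{-1/80})$.

Let $p_1\le p\le p_1+\Lambda/\chi_1$, with $\Lambda$ constant. Splitting a path at its last exit from the $p_1$-cluster of its starting point gives $T_p\le T_{p_1}+\Theta T_p$. Here $\Theta$ is $(p-p_1)/(1-p_1)$ times the product of $T_{p_1}$ and the adjacency matrix. Thus $\Theta\le C_\Lambda/n+\Theta_1$, where $\Theta_1\ge0$ is invariant with row sums at most $1/2$. Iterating,
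$$T_p\le S+2C_\Lambda\chi(p)/n,\qquad S=\sum_{i\ge0}\Theta_1^iT_{p_1}.$$

The rows of $S$ have sum at most $2\chi_1$, and their $\ell^{9/8}$ norm is bounded independently of $\Lambda$. So $T_p^j\le S^j+C'_\Lambda\chi^j/n$ for $j=3,4$. By (4.7), $\chi'\ge c\chi^2$ as long as $C'_\Lambda\chi^3/n\le1/4$, with $c$ independent of $\Lambda$. Take $\Lambda=2/c$, and then $\theta$ small. Integration shows that $\chi$ reaches $\theta n^{1/3}$ before $p_1+\Lambda/\chi_1$. □

**6. Proofs of the theorems.** We first prove them with $\bar p$ in place of $p^*$. Write $\mathcal C=\mathcal C(o)$. By Corollary 1,
$$\chi(p)\asymp(\bar p-p+n^{-1/3})^{-1},\qquad p\le\bar p.\tag{6.1}$$

*Preliminaries.* We claim that
$$P_p(|\mathcal C|\ge s)\lesssim\eta:=s^{-1/2}+(p-\bar p)_+.\tag{6.2}$$
We use the entropy method of [9]. Assume that $p\ge\bar p$ and $\eta$ is small. Compare the laws of $\mathcal C$ at $\bar p-\eta$ and at $p$. Their relative entropy is $\lesssim\eta^2\chi(\bar p-\eta)\lesssim\eta$, and it bounds their squared Hellinger distance. At $\bar p-\eta$ the event has probability $\lesssim1/(\eta s)\le\eta$. This proves (6.2).

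Let $\mathcal S=\partial_p\log\mathrm{wt}(\mathcal C)$, so that $E\mathcal S^2\lesssim\chi$ and $\chi'=E[|\mathcal C|\mathcal S]$. As in [10], the Cauchy–Schwarz inequality gives $E|\mathcal C|^2\gtrsim\chi^3$ for $p\le\bar p$. With (1.2) this implies
$$P(c\chi^2\le|\mathcal C|\le C\chi^2)\gtrsim1/\chi.\tag{6.3}$$
Let $Z(s)$ count the vertices in clusters of size at least $s$. By BK,
$$\mathrm{Var}\,Z(s)\le n\chi,\qquad P(L_n\ge s)\le EZ(s)/s.\tag{6.4}$$

*Subcritical case.* By (1.2), $P(|\mathcal C|\ge s)\lesssim(\chi/s)e^{-s/(4\chi^2)}$. The upper bound follows from (6.4).

For the lower bound put $k=c_1\log(n/\chi^3)$, and choose $p'\le\bar p$ with $\chi(p')=\sqrt k\,\chi$. Then $p'-p\lesssim1/\chi$. At $p'$, on half of the event (6.3) we also have $|\mathcal S|\lesssim\chi(p')$. By Taylor's formula, the weights of such a cluster at $p$ and $p'$ differ by a factor $e^{O(k)}$. Hence $P_p(|\mathcal C|\ge ck\chi^2)\gtrsim\chi^{-1}e^{-Ck}$. For small $c_1$, (6.4) shows that whp $L_n\ge ck\chi^2$.

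*Nearcritical case.* By (6.2) and (6.4),
$$P(L_n\ge s)\lesssim ns^{-3/2}+(p-\bar p)_+\,n/s.$$
This gives the upper bounds in Theorems 2 and 3. At $\bar p-\Lambda n^{-1/3}$, (6.3) and (6.4) give $L_n\gtrsim\Lambda^{-2}n^{2/3}$ with probability $1-O(\Lambda^{-3})$. Monotonicity completes the proof of Theorem 2.

*Supercritical case.* We sprinkle on a graph whose vertices are subcritical clusters, a device used in [5]. Let $\Lambda$ be a large constant, and let $\varepsilon\le n^{-1/4}$ with $n^{1/3}\varepsilon$ large in terms of $\Lambda$. Work at the parameter below $\bar p$ where $\chi=\Lambda/\varepsilon$, and put $N=n/\chi^3$.

Let $e(\mathcal A,\mathcal B)$ count the edges of $G$ between distinct clusters. Russo's formula, (1.2) and Corollary 1 give
$$E\sum|\mathcal A||\mathcal B|\,e(\mathcal A,\mathcal B)\asymp n\chi^2,\qquad E\sum|\mathcal A||\mathcal B|\,e(\mathcal A,\mathcal B)^2\lesssim\chi^2nT^4(o,o)\lesssim\chi^6.$$
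The last step uses $\chi^4\ge n$.

Call a cluster *medium* if its size is in $[a\chi^2,\chi^2/a]$. By (6.2) and (1.2), pairs that are not both medium contribute $O(\sqrt a\,n\chi^2)$ to the first sum. Fix $a$ small. Summing over medium pairs,
$$E\sum e(\mathcal A,\mathcal B)\gtrsim N^2\,\frac{\chi^4}n,\qquad E\sum e(\mathcal A,\mathcal B)^2\lesssim N^2\Big(\frac{\chi^4}n\Big)^2.$$

The number of medium clusters is at most $Z(a\chi^2)/(a\chi^2)$, which has mean and variance $O(N)$. By the Cauchy–Schwarz inequality, it follows that with probability $\gtrsim1$ there are $O(N)$ medium clusters, and $\gtrsim N^2$ pairs of them have $e(\mathcal A,\mathcal B)\gtrsim\chi^4/n$. The graph of these pairs has a subgraph of minimum degree $\gtrsim N$. None of these constants depends on $\Lambda$.

Raise the parameter to $\bar p+\varepsilon$. These pairs become joined independently, each with probability $\gtrsim\varepsilon\chi^4/n=\Lambda/N$. For large $\Lambda$, a search in the subgraph dominates a supercritical branching process until it has found a constant multiple of $N$ clusters. Thus
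$$P_{\bar p+\varepsilon}(L_n\ge c\,\varepsilon n)\ge c.\tag{6.5}$$

Hutchcroft [15, Theorem 2.2] proved that on any finite graph, with $M=\min\{m:P(L_n\ge m)\le1/e\}$,
$$P(L_n\ge uM)\le e^{-u/9}\quad(u\ge1),\qquad P(L_n<uM)\le27u\quad(u>0).$$
The first bound and (6.5) give $M\gtrsim\varepsilon n$. The second then gives the lower bound in Theorem 3.

Finally, $\chi\ge EL_n^2/n$, so (6.5) yields $\chi(\bar p+\varepsilon)\gtrsim\varepsilon^2n$. Hence $0\le p^*-\bar p\lesssim n^{-1/3}$, and we may replace $\bar p$ by $p^*$ in all three theorems. □
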